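\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\mc}[1]{\mathscr{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cc}{c_{\mathrm{CLTT}}}
\newcommand{\ud}{\overline{d}}
\newcommand{\ld}{\underline{d}}
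\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The leading constant and the Brauer group]{The leading constant for Campana points is not determined by the Brauer group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the revised Manin-type conjecture for Campana points due to Chow, Loughran, Takloo-Bighash and Tanimoto. We obtain an asymptotic formula for Campana points on the variety of complete conics, in which thin sets are negligible and a transcendental Brauer class changes the leading constant. We then show that enlarging the Brauer group does not repair the conjecture. When the orbifold fundamental group is non-abelian, heights with identical Brauer-twisted Tamagawa volumes can give counts which differ by an arbitrarily large factor. This happens for orbifolds on the projective line, and even for rational points on a smooth Fano variety.
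\end{abstract}

\subjclass[2020]{11D45 (primary), 14G05, 14F22 (secondary)}
\keywords{Campana orbifolds, Manin's conjecture, Brauer group, ternary quadratic forms}

\maketitle

\section{Introduction}

The Campana points of an orbifold $(X,D)$ are the rational points of $X$ which, at every prime, meet each component of $D$ either not at all or to at least a prescribed order. Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTVA} conjectured that on a Fano orbifold, the number of such points of height at most $B$ outside a thin set is asymptotic to $cB^a(\log B)^{b-1}$, and they proposed a formula for $c$ modelled on those of Peyre \cite{Peyre} and Batyrev and Tschinkel \cite{BT}.

The constant has turned out to be more delicate than the exponents. Shute \cite{Shute} found that the proposed value is wrong for squareful values of certain binary quadratic forms. (A nonzero integer is \emph{squareful} if no prime divides it exactly once.) He also showed that for $(\PP^1,\frac12[0]+\frac12[1]+\frac12[\infty])$ it disagrees with a prediction of Browning and Van Valckenborgh \cite{BVV}. The latter has recently been confirmed by van Rijn and by Bernert and Diao; see \cite{BD}. In both examples the true constant is an infinite sum of Peyre constants of conics.

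In response, Chow, Loughran, Takloo-Bighash and Tanimoto \cite[Section 8]{CLTT} put forward a new constant $\cc$. It is a sum of Tamagawa volumes, twisted by the algebraic elements of a \emph{Campana Brauer group}. We call the resulting statement the \emph{CLTT conjecture}, and recall it in Section \ref{sec:conj}. Its authors verify it for wonderful compactifications of adjoint groups, and Pohl \cite{Pohl} has shown that it gives the right answer for $S$-squareful values of Shute's forms. In this paper we show that the CLTT conjecture is false, for two independent reasons.

Our first counting problem concerns ternary quadratic forms. Let $q$ be a non-singular symmetric $3\times3$ matrix with coprime integer entries, and write its elementary divisors as $1,d_1,d_1d_2$. Thus $d_1$ is the greatest common divisor of the entries of the adjugate $\adj q$, and $|\det q|=d_1^2d_2$. Let $\mc{C}$ be the set of such $q$, up to sign, for which $d_1$ and $d_2$ are both squareful. This is the set of Campana points of the Fano orbifold $(X,\frac12D_1+\frac12D_2)$, where $X$ is the variety of complete conics and $D_1,D_2$ are its two boundary divisors. The class $L=D_1+D_2$ is proportional to the log anticanonical class, and it carries the height
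\begin{equation}\label{standard height}
H^0(q)=\|q\|\cdot\|\adj q\|/d_1,
\end{equation}
where $\|\cdot\|$ is the Euclidean norm on $3\times 3$ matrices. For a place $v$ of $\Q$, we put $\chi_v(q)=1$ if $q$ is isotropic over $\Q_v$, and $\chi_v(q)=-1$ otherwise.

\begin{theorem}\label{thm:conics}
Let $H$ be the height attached to any adelic metric on $L$, and let $\mc{T}$ be any thin set, possibly empty. Then
\[
\#\{q\in\mc{C}\setminus\mc{T}:H(q)\leq B\}\sim cB^{3/2}\log B,\qquad c=\Big(1+\prod_v\theta_v\Big)\cc>0,
\]
where $\theta_v$ is the mean value of $\chi_v$ on the $v$-adic Campana points, with respect to the Tamagawa measure defined by $H$.
\end{theorem}

\begin{corollary}\label{cor:false}
The CLTT conjecture is false. For the height \eqref{standard height} we have $c>\cc$, and as the metric on $L$ varies, the ratio $c/\cc$ takes every value in $(0,2)$.
\end{corollary}

Both constants are given explicitly in \eqref{explicit cltt} and \eqref{explicit c} for the height $H^0$. No choice of thin set can account for the discrepancy. It is caused by the Brauer class of the universal conic, which belongs to the Campana Brauer group but is transcendental.

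It is natural to try to repair the conjecture by admitting transcendental classes. The full Brauer group has been advocated in related counting problems by Loughran, Rome and Sofos \cite{LRS} and by Loughran and Santens \cite{LS}. Our remaining results show that no repair of this kind is possible. We call two heights \emph{Brauer equivalent} if they give the same twisted local volumes at every place, for every element of the full Campana Brauer group. Any formula built from these volumes assigns the same constant to both heights.

\begin{theorem}\label{thm:triangle}
Let $m_0,m_1,m_\infty\geq2$ satisfy $a=\frac1{m_0}+\frac1{m_1}+\frac1{m_\infty}-1>0$, and assume that $(m_0,m_1,m_\infty)\neq(2,2,2)$. Let $\mc{C}_{\mathbf m}$ be the set of Campana $\Z$-points of $\PP^1$ with these multiplicities at $0,1,\infty$. For any thin set $\mc{T}$, any height $H$ on $\OO(1)$ and any $M>0$, there is a Brauer equivalent height $H'$ such that
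\[
\liminf_{B\to\infty}B^{-a}\,\#\{x\in\mc{C}_{\mathbf m}\setminus\mc{T}:H'(x)\leq B\}>M.
\]
\end{theorem}

Among the Fano orbifolds supported on $0,1,\infty$, the one studied in \cite{BVV} and \cite{Shute} is therefore the only one for which the CLTT conjecture can hold with a thin set independent of the metric.

The same phenomenon occurs when $D=0$. The Hilbert scheme $\Hilb^3(\PP^3)$ is a smooth Fano variety over $\Q$. Let $L$ be the big and nef class pulled back from $\OO(1)$ by the map sending a subscheme to its Chow form. Let $\mc{P}$ be the set of closed points of degree $3$ in $\PP^3_\Q$ which do not lie on a line. Its complement in $\Hilb^3(\PP^3)(\Q)$ is thin. The complement consists of proper closed subsets and of the subschemes having a rational point, and the latter contribute $\gg B^4\log B$ points, more than the predicted order $B^4$.

\begin{theorem}\label{thm:hilb}
For any height $H$ on $L$, we have $\#\{x\in\mc{P}:H(x)\leq B\}\asymp B^4$. For any $\eps>0$, there is a Brauer equivalent height $H'$ such that
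\[
\liminf_{B\to\infty}B^{-4}\,\#\{x\in\mc{P}:H'(x)\leq B\}<\eps .
\]
\end{theorem}

Here there are too few points, so the removal of a further thin set cannot help. We deduce both theorems from Theorem \ref{thm:general}, which applies to any Fano orbifold with non-abelian fundamental group over any number field. In Remark \ref{rem:proposal} we describe the shape of constant that our examples suggest.

We now indicate the sources of our methods. The proof of Theorem \ref{thm:conics} occupies Sections \ref{sec:conics} and \ref{sec:thin}. It follows the orbit counting method of Duke, Rudnick and Sarnak \cite{DRS} and Eskin and McMullen \cite{EM}, in the adelic form developed by Borovoi and Rudnick \cite{BR} and Gorodnik and Oh \cite{GO}; see also \cite{Hom} for recent work on Manin's conjecture for homogeneous spaces. Our points fill infinitely many rational orbits, and we treat these together using the equidistribution theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. A sum of two Euler products arises for the same reason in work of Ibukiyama and Saito \cite{IS} on zeta functions of symmetric matrices.

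Section \ref{sec:pi1} builds on an idea of Harari \cite{Harari}, who used Frobenius elements in a commutator subgroup to produce failures of weak approximation which the Brauer group does not detect. Santens \cite[Section 6]{Santens}, writing on integral points, has already drawn attention both to transcendental classes and to the condition that the fundamental group be abelian. The count in Theorem \ref{thm:hilb} is in the spirit of work of Schmidt \cite{Schmidt} and Widmer \cite{Widmer} on points of fixed degree.

\section{The revised Manin-type conjecture for Campana points}\label{sec:conj}

In this section we fix notation and state the conjecture, following \cite{PSTVA} and \cite[Section 8]{CLTT}; see also \cite[Section 3]{Pohl}. We work over a number field $K$, and a bar denotes base change to $\ov K$.

\begin{definition}
A \emph{Fano orbifold} is a pair $(X,D)$, where $X$ is a smooth projective geometrically integral variety, $D=\sum_\alpha(1-1/m_\alpha)D_\alpha$ has strict normal crossings support, the $m_\alpha\geq2$ are integers, and $-(K_X+D)$ is ample. We allow $D=0$.
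\end{definition}

Fix a regular proper model $\mc{X}$ of $X$ over a ring of $S$-integers, and let $\mc{D}_\alpha$ be the closure of $D_\alpha$. A point $x\notin\supp D$ satisfies the \emph{Campana condition} at $v\notin S$ if each intersection multiplicity $n_v(\mc{D}_\alpha,x)$ is either $0$ or at least $m_\alpha$. A \emph{Campana point} is a rational point satisfying this condition at all $v\notin S$. A set of rational points is \emph{thin} if it lies in the union of a proper closed subset and finitely many sets $\varphi(V(K))$, where $V$ is integral and projective, and $\varphi\colon V\to X$ is generically finite and dominant of degree at least $2$.

Let $L$ be big and nef. By a \emph{height} on $L$ we mean the function $H=\prod_vH_v$ attached to an adelic metric. Any other height is obtained by multiplying finitely many of the $H_v$ by positive continuous functions on $X(K_v)$. Let $a$ be least such that $aL+K_X+D$ lies in the effective cone $\Lambda_{\rm eff}$, and let $b$ be the codimension of the minimal face containing this class. We assume throughout that the class is represented by an effective $\Q$-divisor $E$ which is \emph{rigid}, meaning of Iitaka dimension zero. We put
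\[
U=X\setminus\supp E,\qquad X^\circ=U\setminus\supp D,
\]
and we let $\mc{X}^\circ$ be a model of $X^\circ$.

On $X^\circ$, the $\Q$-line bundles $aL$ and $-K_X$ are identified. The metric therefore defines a Tamagawa measure $\tau_v$ on $X^\circ(K_v)$. Multiplying $H_v$ by a function $\phi$ multiplies $\tau_v$ by $\phi^{-a}$. For almost all $v$, each residue disc in $\mc{X}^\circ(\OO_v)$ has measure $(Nv)^{-\dim X}$. Let $\Omega_v\subseteq X^\circ(K_v)$ be the open set cut out by the Campana condition, with $\Omega_v=X^\circ(K_v)$ for $v\in S$.

\begin{definition}
The \emph{Campana Brauer group} $\Br(X,D,L)$ consists of the $\beta\in\Br X^\circ$ whose residue along $D_\alpha$ is killed by $m_\alpha$ for every $D_\alpha\not\subseteq\supp E$. Its \emph{algebraic part} $\Br_1(X,D,L)$ is the kernel of the map to $\Br\ov{X^\circ}$. For $\beta\in\Br(X,D,L)$ we put
\[
\widehat\tau_v(\beta)=\int_{\Omega_v}e^{2\pi i\inv_v\beta(x)}\dd\tau_v(x),\qquad
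\widehat\tau(\beta)=L^*(1,\Pic\ov U)\prod_v\lambda_v^{-1}\widehat\tau_v(\beta).
\]
Here $L^*$ is the leading Laurent coefficient of the Artin $L$-function, $\lambda_v=L_v(1,\Pic\ov U)$ for finite $v$, and $\lambda_v=1$ otherwise. For a subgroup $\mc{B}\subseteq\Br(X,D,L)$, two heights are \emph{$\mc{B}$-equivalent} if they give the same $\widehat\tau_v(\beta)$ for all $v$ and all $\beta\in\mc{B}$. They are \emph{Brauer equivalent} if this holds for $\mc{B}=\Br(X,D,L)$.
\end{definition}

\begin{conjecture}[Chow, Loughran, Takloo-Bighash, Tanimoto]
If the set of Campana points is not thin, then there is a thin set $\mc{T}$ such that the number of Campana points $x\notin\mc{T}$ with $H(x)\leq B$ is asymptotic to $\cc B^a(\log B)^{b-1}$, where
\begin{equation}\label{cltt}
\cc=\frac{\alpha}{a(b-1)!}\sum_{\beta\in\Br_1(X,D,L)/\Br K}\widehat\tau(\beta).
\end{equation}
\end{conjecture}

The effective cone constant $\alpha$ is that of \cite[Section 3.3]{PSTVA}, and does not depend on the metric. We need its value only when $E=0$. It is then the product of the numbers $1/m_\alpha$ and of $\int_{\Lambda_{\rm eff}^*}e^{-\langle L,y\rangle}\dd y$, where the lattice dual to $\Pic X$ has covolume $1$.

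\section{Ternary quadratic forms with squareful invariants}\label{sec:conics}

We identify $\PP^5$ with the space of symmetric $3\times3$ matrices up to scaling. The $2\times2$ minors cut out the Veronese surface, which is smooth over $\Z$. Let $\mc{X}$ be the blow-up of $\PP^5_\Z$ along it, and let $X=\mc{X}_\Q$. We write $D_1$ for the exceptional divisor and $D_2$ for the strict transform of $\{\det q=0\}$, and we take $D=\frac12D_1+\frac12D_2$ and $S=\{\infty\}$. The determinant vanishes on $\mc{X}$ along $2\mc{D}_1+\mc{D}_2$. Hence $n_p(\mc{D}_i,q)=\nu_p(d_i)$, where $\nu_p$ is the $p$-adic valuation, and the Campana points form the set $\mc{C}$ from the introduction.

We compute $\cc$ in Section \ref{sec:prediction}, and we count the points in Section \ref{sec:count}.

\subsection{The constant from the CLTT conjecture}\label{sec:prediction}
Let $h$ be the pullback of the hyperplane class. Then $h,D_1$ is a basis of $\Pic X=\Pic\ov X$, and
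\[
D_2=3h-2D_1,\qquad K_X=-6h+2D_1=-2L,\qquad -(K_X+D)=\tfrac32L.
\]
The map $q\mapsto(q,\adj q)$ embeds $X$ in $\PP^5\times\PP^5$, and $L$ is the restriction of $\OO(1,1)$. So $(X,D)$ is Fano, and we have $E=0$, $a=3/2$ and $b=2$. The two projections contract $D_1$ and $D_2$, which therefore span $\Lambda_{\rm eff}$. They generate a subgroup of index $3$ in $\Pic X$, whence $\alpha=\frac14\cdot\frac13$.

The variety $X^\circ$ parametrises smooth plane conics. Let $\mc{Q}\in\Br X^\circ$ be the class of the universal conic, so that $e^{2\pi i\inv_v\mc{Q}(q)}=\chi_v(q)$.

\begin{lemma}\label{lem:brauer}
We have $\Br_1(X,D,L)=\Br\Q$, and $\Br(X,D,L)/\Br\Q$ has order $2$, with generator $\mc{Q}$.
\end{lemma}

\begin{proof}
If $\beta\in\Br(X,D,L)$, then $2\beta$ is unramified on the rational variety $X$, and so it is constant. The variety $\ov{X^\circ}$ has only constant units and has Picard group $\Z/3\Z$. By the Hochschild--Serre spectral sequence, $3\beta$ is constant whenever $\beta$ is algebraic. This proves the first claim, and shows that $\Br(X,D,L)/\Br\Q$ embeds in $(\Br\ov{X^\circ})[2]$.

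The space $\{\det q=1\}=\mathrm{SL}_3(\C)/\mathrm{SO}_3(\C)$ is an unramified triple cover of $X^\circ(\C)$. It is simply connected with $\pi_2=\Z/2\Z$. Hence $H^2(\ov{X^\circ},\mu_2)$ has order at most $2$, and so does its quotient $(\Br\ov{X^\circ})[2]$. Finally, $2\mc{Q}=0$, and $\mc{Q}$ is not constant because $\chi_\infty$ takes both signs.
\end{proof}

It follows from \eqref{cltt} that
\begin{equation}\label{prediction}
\cc=\frac{\widehat\tau(0)}{18}=\frac1{18}\,\tau_\infty(\Omega_\infty)\prod_p(1-p^{-1})^2\tau_p(\Omega_p).
\end{equation}

We make the measures explicit. The group $G=\mathrm{PGL}_3$ acts on $X$ by $g\cdot q=gqg^t$. On the chart $q_{11}=1$ we use the coordinates
\begin{equation}\label{chart}
q=\begin{pmatrix}1&w^t\\ w&ww^t+r\end{pmatrix},
\end{equation}
where $w\in\A^2$ and $r$ is a symmetric $2\times2$ matrix. The form $\omega=(\det r)^{-2}\dd w\dd r$ extends to a $G$-invariant gauge form on $X^\circ$, with divisor $-2D_1-2D_2$. We put $\mu_v=|\omega|_v$. The height \eqref{standard height} is the product of the local heights
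\[
H^0_v(q)=\|q\|_v\|q^{-1}\|_v\geq1,
\]
where $\|\cdot\|_p$ is the maximum norm. A general height has $H_v=\phi_vH_v^0$, with $\phi_v$ positive and continuous on $X(\Q_v)$ and $\phi_v=1$ for almost all $v$. Its Tamagawa measures are $\tau_v=H_v^{-3/2}\mu_v$.

For a prime $p$, let $V_{ij}\subseteq X^\circ(\Q_p)$ be the set where $\nu_p(d_1)=i$ and $\nu_p(d_2)=j$. We have $H_p^0=p^{i+j}$ on $V_{ij}$, and $\Omega_p$ is the union of the $V_{ij}$ with $i,j\neq1$.

\begin{lemma}\label{lem:local}
For every prime $p$, we have
\[
\mu_p(V_{ij})=(1-p^{-3})p^{i+j}\times\begin{cases}1,&\text{if }ij=0,\\1-p^{-2},&\text{otherwise.}\end{cases}
\]
The mean value of $\chi_p$ on $V_{ij}$ is $|2|_p$ if $i$ and $j$ are both even, it is $|2|_p/p$ if one of them is zero and the other is odd, and it is $0$ in all other cases.
\end{lemma}

\begin{proof}
The group $G(\Z_p)$ preserves $\mu_p$, $\chi_p$ and $V_{ij}$. The involution $q\mapsto q^{-1}$ sends $\omega$ to an invariant form, hence to $\pm\omega$. It preserves $\chi_p$ and exchanges $V_{ij}$ with $V_{ji}$. So it is enough to treat the cases $i\geq1$ and $i=j=0$.

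Suppose that $i\geq1$. Then $q$ reduces to one of the $p^2+p+1$ points of the Veronese surface, and these are permuted transitively by $G(\Z_p)$. We may therefore take $q$ as in \eqref{chart}, with $w\in p\Z_p^2$ and $r=p^ir'$. Here $r'$ is primitive, and $\delta=-\det r'$ has valuation $j$. If $j=0$, such $r'$ have measure $1-p^{-1}$. If $j\geq1$, then $r'$ reduces to one of the $p^2-1$ matrices of rank one. Each of these has a nonzero diagonal entry, so $\delta$ is uniformly distributed in $p\Z_p$ on its residue class. The measure of the $r'$ is then $(1-p^{-2})(1-p^{-1})p^{-j}$. Multiplying by $(p^2+p+1)p^{-2}p^{-3i}p^{4i+2j}$ gives $\mu_p(V_{ij})$.

The form $q$ is equivalent to $\langle1\rangle\perp r$. Hence $\chi_p(q)$ is the Hilbert symbol $(-n,\delta)_p$, for any nonzero value $n$ of $r$. Scaling $r$ by a unit $u$ multiplies this by $(u,\delta)_p$, so the $r'$ for which $\Q_p(\sqrt\delta)$ is ramified contribute nothing to the mean. For the other $r'$, we have $\chi_p(q)=1$ if $\delta$ is a square, and $\chi_p(q)=(-1)^{\nu_p(n)}$ if it is not.

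\smallskip\noindent\emph{Case 1. $j\geq1$}: We may take $\nu_p(n)=i$. For odd $j$ the extension is always ramified. For even $j$, each of the two unramified square classes accounts for a proportion $|2|_p/2$ of the values of $\delta$. The mean is $|2|_p(1+(-1)^i)/2$.

\smallskip\noindent\emph{Case 2. $j=0$ and $p$ odd}: Again we may take $\nu_p(n)=i$, and so $\chi_p(q)=(\frac\delta p)^i$. The sum of $(\frac\delta p)$ over the $p^3-p^2$ non-singular $r'$ modulo $p$ is $p^2-p$. The mean is $1$ for even $i$ and $1/p$ for odd $i$.

\smallskip\noindent\emph{Case 3. $j=0$ and $p=2$}: Three of the four classes of $r'$ modulo $2$ have an odd diagonal entry. On these $\delta$ is uniform in $\Z_2^\times$, and the mean is $(1+(-1)^i)/4$ as in Case 1. On the fourth class the diagonal entries are $2s,2t$, and $\delta\equiv1+4st\pmod8$. Thus $\delta$ is a square unless $st$ is odd, in which case we may take $\nu_2(n)=i+1$. The mean on this class is
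\begin{equation}\label{even class}
\tfrac34+\tfrac14(-1)^{i+1}.
\end{equation}
Overall we obtain $1/2$ for even $i$ and $1/4$ for odd $i$.

\smallskip
Finally, there are $p^5-p^2$ non-singular points in $\PP^5(\F_p)$, which gives $\mu_p(V_{00})$. For odd $p$ we have $\chi_p=1$ on $V_{00}$. Over $\F_2$, all non-singular symmetric bilinear forms of rank $3$ are equivalent. For $p=2$ we may thus take $q$ as in \eqref{chart} with $r$ in the fourth class of Case 3, and \eqref{even class} with $i=0$ gives the mean $1/2$.
\end{proof}

When $H_p=H_p^0$, we sum the geometric series in $i$ and $j$ to obtain
\begin{align}
(1-p^{-1})^2\,\widehat\tau_p(0)&=(1-p^{-3})\big((1+p^{-3/2})^2-p^{-4}(1+p^{-1/2})^2\big),\label{euler0}\\
(1-p^{-1})^2\,\widehat\tau_p(\mc{Q})&=|2|_p(1-p^{-3})\big(1+2p^{-5/2}-2p^{-7/2}-p^{-4}\big).\label{euler1}
\end{align}
For such $p$, the ratio $\theta_p=\widehat\tau_p(\mc{Q})/\widehat\tau_p(0)$ satisfies
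\begin{equation}\label{theta p}
0<\theta_p<1,\qquad\theta_p=1+O(p^{-3/2}).
\end{equation}

\subsection{The asymptotic formula}\label{sec:count}
In order to handle thin sets later, we allow congruence conditions. Let $W_p\subseteq X(\Q_p)$ be compact open sets, with $W_p=X(\Q_p)$ for almost all $p$. We define $\widehat\tau_W$ in the same way as $\widehat\tau$, with $\Omega_p\cap W_p$ in place of $\Omega_p$.

\begin{theorem}\label{thm:count}
For any height $H$ on $L$, the number $N_W(B)$ of $q\in\mc{C}$ with $H(q)\leq B$ and $q\in W_p$ for all $p$ satisfies
\[
N_W(B)=\Big(\frac{\widehat\tau_W(0)+\widehat\tau_W(\mc{Q})}{18}+o(1)\Big)B^{3/2}\log B.
\]
\end{theorem}

We may assume that each $\Omega_p\cap W_p$ is non-empty. Let $\A$ denote the adeles of $\Q$. On $X^\circ(\A)$ we have the measure $\mu=\mu_\infty\times\mu_f=\prod_v\mu_v$ and the function $\chi=\prod_v\chi_v$. The determinant is a well defined map from $X^\circ(\A)$ to $\A^\times/\A^{\times3}$. Put
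\[
R(B)=\{y\in X^\circ(\A):H(y)\leq B,\ y_p\in\Omega_p\cap W_p\text{ for all }p\},
\]
so that $N_W(B)=\#(X^\circ(\Q)\cap R(B))$.

\begin{lemma}\label{lem:volume}
Let $J\subseteq X^\circ(\R)$ be a Borel set, let $k\in\{0,1\}$, and let $\eta$ be a character of $\A^\times/\Q^\times$ with $\eta^3=1$. Put $\xi(y)=1_J(y_\infty)\chi(y)^k\eta(\det y)$. Then
\[
\int_{R(B)}\xi\dd\mu=(\gamma+o(1))B^{3/2}\log B,
\]
where $\gamma=0$ if $\eta\neq1$, and otherwise
\[
\gamma=\frac16\int_J\chi_\infty^k\dd\tau_\infty\,\prod_p(1-p^{-1})^2\int_{\Omega_p\cap W_p}\chi_p^k\dd\tau_p .
\]
\end{lemma}

\begin{proof}
Write $\sigma=\Re s$. The integral $I(s)=\int_{R(\infty)}\xi H^{-s}\dd\mu$ is a product of local integrals $I_v(s)$. If $t_1,t_2$ are local equations for $D_1,D_2$, then $H_v^{-\sigma}\mu_v$ is comparable to $|t_1t_2|_v^{\sigma-2}$ times a smooth measure on $X(\Q_v)$. Each $I_v$ is therefore holomorphic for $\sigma>1$.

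For almost all $p$, we have $\eta(\det y)=\eta(p)^{2i+j}$ on $V_{ij}$, and $\chi_p=1$ on $V_{00}$, $V_{20}$ and $V_{02}$. Lemma \ref{lem:local} gives
\[
I_p(s)=1+(\eta(p)+\ov\eta(p))p^{2-2s}+O(p^{-3}+p^{3-3\sigma})\qquad(\sigma\geq4/3).
\]
Hence $I(s)$ converges absolutely for $\sigma>3/2$, and equals $L(2s-2,\eta)L(2s-2,\ov\eta)$ times a function holomorphic for $\sigma>4/3$. Since $\zeta(2s-2)$ has residue $1/2$, the function $(s-\frac32)^2I(s)$ is holomorphic for $\sigma>4/3$ and takes the value $3\gamma/2$ at $s=3/2$. We conclude by applying the Tauberian theorem of Delange \cite{Delange} to the positive measures $\mu$, $(2+\Re\xi)\mu$ and $(2+\Im\xi)\mu$.
\end{proof}

We next relate $N_W(B)$ to such integrals. For a semisimple group $\mathbf H$ over $\Q$, we write $[\mathbf H]=\mathbf H(\A)/\mathbf H(\Q)$ and use the Tamagawa measure. The stabiliser $G_x$ of $x\in X^\circ(\Q)$ is isomorphic to $\mathrm{SO}(x)$. We denote its spin cover by $\iota\colon\widetilde G_x\to G_x$. The spaces $[G]$, $[G_x]$ and $[\widetilde G_x]$ have volumes $3$, $2$ and $1$ respectively \cite{Weil}.

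Over any field of characteristic zero, similarity classes of non-singular ternary forms correspond bijectively to quaternion algebras. So the $G(\Q_v)$-orbits on $X^\circ(\Q_v)$ are the fibres of $\chi_v$, and the $G(\Q)$-orbits on $X^\circ(\Q)$ correspond to the families of signs which are almost all $1$ and have product $1$. Moreover $G(\Z_p)$ is transitive on $V_{00}$ for odd $p$. It follows that
\[
\{y\in X^\circ(\A):\chi(y)=1\}=\bigsqcup_{x\in G(\Q)\backslash X^\circ(\Q)}G(\A)x .
\]
On each orbit, $\mu$ is the quotient of the Tamagawa measures of $G$ and $G_x$. For $\psi\in C_c^\infty([G])$ and $y=gx$, let $P\psi(y)=\frac12\int_{[G_x]}\psi(gh)\dd h$. Unfolding the orbits one at a time, we find that
\begin{equation}\label{unfold}
\int_{[G]}\psi(g)\,\#\{x\in X^\circ(\Q):gx\in R(B)\}\dd g=\int_{R(B)}(1+\chi)P\psi\dd\mu,
\end{equation}
where the integrand on the right is taken to be zero when $\chi=-1$.

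Let $G(\A)^+$ be the image of $\mathrm{SL}_3(\A)$ in $G(\A)$, and let $\pi^+$ be the orthogonal projection of $L^2([G])$ onto the $G(\A)^+$-invariant functions. Fix a relatively compact open neighbourhood $O=O_\infty\times G(\widehat\Z)$ of the identity. We use the following case of the main theorem of \cite{EMMV}.

\begin{lemma}[{\cite[Theorem 1.5]{EMMV}}]\label{lem:emmv}
There is a constant $\kappa>0$ with the following property. Let $\mathbf H$ be a simply connected semisimple $\Q$-group, and let $\iota\colon\mathbf H\to G$ be a $\Q$-homomorphism with finite kernel whose image is a maximal proper subgroup over $\ov\Q$. For $g\in G(\A)$, let $\nu_g$ be the image of the invariant probability measure on $[\mathbf H]$ under $h\mapsto g\iota(h)$. Let $m_g$ be the Haar measure on $g\iota(\mathbf H(\A))g^{-1}$ which projects to $\nu_g$. Then for $\psi\in C_c^\infty([G])$, uniformly in $\mathbf H$, $\iota$ and $g$, we have
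\[
\int\psi\dd\nu_g-\pi^+\psi(g)\ll_\psi m_g(O)^\kappa.
\]
\end{lemma}

The left hand side is bounded, so we may assume that $\kappa\leq1$. For $y\in X^\circ(\A)$, we write $y_f$ for its finite part and put $d(y)=\prod_pH_p^0(y_p)$.

\begin{lemma}\label{lem:period}
Let $J\subseteq X^\circ(\R)$ be compact and let $\eps>0$. If $y=gx$ with $g\in G(\A)$, $x\in X^\circ(\Q)$ and $y_\infty\in J$, then
\[
P\psi(y)-\pi^+\psi(g)\ll_{\psi,J,\eps}d(y)^\eps\,\mu_f\big(G(\widehat\Z)y_f\big)^{-\kappa}.
\]
\end{lemma}

\begin{proof}
The group $G_x$ is its own normaliser in $G$ and acts irreducibly on $\mathfrak{sl}_3/\mathfrak{so}_3$, so it is maximal. We apply Lemma \ref{lem:emmv} with $\mathbf H=\widetilde G_x$. Since $G_x(\Q)$ acts on $\widetilde G_x$ by $\Q$-automorphisms, the measure $\nu_h$ for $h\in G_x(\A)$ depends only on the class of $h$ in $[G_x]$. Its average over $[G_x]$ is the invariant probability measure on $[G_x]$. Hence $P\psi(y)$ is the average of $\int\psi\dd\nu_{gh}$. We also have $ghx=y$, and $\pi^+\psi(gh)=\pi^+\psi(g)$ because $G_x(\A)$ lies in the normal subgroup $G(\A)^+$. So it suffices to prove that
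\begin{equation}\label{mg bound}
m_g(O)\ll_{J,\eps}d(y)^\eps/\mu_f\big(G(\widehat\Z)y_f\big).
\end{equation}

A rational spinor norm which is everywhere locally trivial is trivial, and so $\iota(\widetilde G_x(\A))\cap G(\Q)=\iota(\widetilde G_x(\Q))$. As $[\widetilde G_x]$ has volume $1$, it follows that $m_g(O)$ is at most the Tamagawa measure of $\iota^{-1}(g^{-1}Og)$. To compute this, fix an invariant gauge form on $G$, give each stabiliser its quotient by $\omega$, and pull this back to the spin cover. Conjugation by $g_v$ identifies $G_x$ with $G_{y_v}$, compatibly with these forms. At a prime $p$ we have
\[
\vol\big(G_{y_p}(\Q_p)\cap G(\Z_p)\big)=\vol(G(\Z_p))\big/\mu_p(G(\Z_p)y_p).
\]
The preimage of this group in the spin cover has at most twice this volume. If $p\nmid2d(y)$, then the group contains elements of non-trivial spinor norm, so the factor $2$ can be omitted. The remaining factors $2$ have product $O_\eps(d(y)^\eps)$. The real place contributes $O_J(1)$, and \eqref{mg bound} follows.
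\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\delta>0$. The group $G(\Z_p)$ preserves $H_p^0$ and $\Omega_p$, and each $X(\Q_v)$ is compact. Hence there is a neighbourhood of the identity in $G(\A)$ whose elements $g$ satisfy
\[
g^{-1}R(e^{-\delta}B)\subseteq R(B)\subseteq g^{-1}R(e^\delta B)\qquad\text{for all }B.
\]
Choose $\psi\in C_c^\infty([G])$ supported on the image of this neighbourhood, with $\psi\geq0$ and $\int\psi=1$. Writing $\Phi(B)$ for either side of \eqref{unfold}, we have
\begin{equation}\label{sandwich}
\Phi(e^{-\delta}B)\leq N_W(B)\leq\Phi(e^\delta B).
\end{equation}

The determinant identifies $G(\A)/G(\A)^+G(\Q)$ with the profinite group $\A^\times/\Q^\times\A^{\times3}$, and $\pi^+\psi$ is a locally constant function on it. For $y=gx$ we have $\det y=(\det g)^2$ in this group. We may therefore write
\[
\pi^+\psi(g)=\sum_\eta c_\eta\,\eta(\det y),
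\]
a finite sum over characters with $\eta^3=1$. The coefficient of the trivial character is the mean value of $\psi$, which is $1/3$. If we replace $P\psi$ by this sum in \eqref{unfold}, then Lemma \ref{lem:volume} gives the main term
\[
\frac13\cdot\frac16\big(\widehat\tau_W(0)+\widehat\tau_W(\mc{Q})+o(1)\big)B^{3/2}\log B.
\]

It remains to bound the error made in this replacement. Let $J\subseteq X^\circ(\R)$ be compact. Both $P\psi$ and $\pi^+\psi$ are bounded by $\sup\psi$. By Lemma \ref{lem:volume}, the region $y_\infty\notin J$ contributes
\[
\ll_\psi\big(\tau_\infty(X^\circ(\R)\setminus J)+o(1)\big)B^{3/2}\log B.
\]

In the region $y_\infty\in J$, we divide the finite parts $y_f$ into $G(\widehat\Z)$-orbits. For $y\in R(B)$, the invariants $d_1,d_2$ are squareful, and $d_1d_2=d(y)\ll B$. This leaves $O(B^{1/2+\eps})$ pairs $(d_1,d_2)$. By the Jordan decomposition of $p$-adic forms, the number of $G(\Z_p)$-orbits on $V_{ij}$ is bounded by an absolute constant, and it is $1$ for $p\nmid2d_1d_2$. So there are $O(B^{1/2+2\eps})$ orbits $\mathfrak o$ in all. Each has $\mu_f(\mathfrak o)\leq d_1d_2\ll B$ by Lemma \ref{lem:local}. By Lemma \ref{lem:period}, this region contributes
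\[
\ll_{\psi,J,\eps}B^\eps\sum_{\mathfrak o}\mu_f(\mathfrak o)^{1-\kappa}\ll B^{3/2-\kappa+3\eps},
\]
which is negligible for $\eps<\kappa/3$.

Letting $J$ exhaust $X^\circ(\R)$, we see that $\Phi(B)$ has the stated main term. The theorem follows from \eqref{sandwich} on letting $\delta\to0$.
\end{proof}

\section{Thin sets and comparison of the constants}\label{sec:thin}

We keep the notation of Section \ref{sec:conics}.

\begin{proof}[Proof of Theorem \ref{thm:conics}]
For $\mc{T}=\emptyset$, the formula follows from Theorem \ref{thm:count} and \eqref{prediction}. We have $|\prod_v\theta_v|<1$ by \eqref{theta p}, and so $c>0$.

It remains to show that a thin set $\mc{T}$ contains $o(B^{3/2}\log B)$ of our points. We may assume that $\mc{T}$ comes from a single closed subset or a single cover. By \cite[Section 3.6]{Serre}, there are $\lambda<1$ and infinitely many primes $p$ for which the image of $\mc{T}$ in $\mc{X}(\F_p)$ has at most $\lambda p^5$ elements. Let $W_p$ be the preimage of this image in $X(\Q_p)$. For large $p$, Lemma \ref{lem:local} gives $\tau_p(\Omega_p\setminus V_{00})\ll1/p$, and hence
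\[
\tau_p(\Omega_p\cap W_p)\leq\lambda+O(1/p)\leq\tfrac12(1+\lambda)\,\tau_p(\Omega_p).
\]
We impose these conditions at $n$ such primes. Since $|\widehat\tau_W(\mc{Q})|\leq\widehat\tau_W(0)$, Theorem \ref{thm:count} yields
\[
\limsup_{B\to\infty}\frac{\#\{q\in\mc{C}\cap\mc{T}:H(q)\leq B\}}{B^{3/2}\log B}\leq2\Big(\frac{1+\lambda}2\Big)^n\cc .
\]
We conclude by letting $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:false}]
By Theorem \ref{thm:conics}, the set $\mc{C}$ is not thin, so the conjecture applies. It fails for every thin set as soon as $\prod_v\theta_v\neq0$.

Take $H=H^0$, and let $\sigma_+$ and $\sigma_-$ be the $\tau_\infty$-measures of the indefinite and the definite forms respectively. From \eqref{euler0} and \eqref{euler1}, we have
\begin{align}
\cc&=\frac{\sigma_++\sigma_-}{18\,\zeta(3)}\prod_p\big((1+p^{-3/2})^2-p^{-4}(1+p^{-1/2})^2\big),\label{explicit cltt}\\
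c&=\cc+\frac{\sigma_+-\sigma_-}{36\,\zeta(3)}\prod_p\big(1+2p^{-5/2}-2p^{-7/2}-p^{-4}\big).\label{explicit c}
\end{align}
In terms of the eigenvalues $\lambda_i$ of $q$, Lebesgue measure on symmetric matrices has density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|$. The functions $H^0_\infty$ and $|\det q|$ depend only on the $|\lambda_i|$. Changing the sign of $\lambda_3$ takes definite triples injectively to indefinite ones, commutes with scaling, and strictly increases the density almost everywhere. Hence $\sigma_+>\sigma_-$, and so $c>\cc$.

Now let $\theta\in(-1,1)$. By \eqref{theta p}, we can choose $z$ with $\prod_{p>z}\theta_p>|\theta|$. For each $p\leq z$, we multiply $H_p$ by a small constant on a non-empty compact open subset of $V_{00}$ on which $\chi_p=1$. This brings $\theta_p$ as close to $1$ as we like, so we can arrange that $\prod_p\theta_p>|\theta|$. Next, let $f_+,f_-\geq0$ be nonzero smooth functions, compactly supported on the indefinite and the definite forms respectively. We multiply $H_\infty$ by $e^{t(f_--f_+)}$. Then $\theta_\infty$ is continuous in $t$ and tends to $\pm1$ as $t\to\pm\infty$. For some $t$ we obtain $c/\cc=1+\theta$.
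\end{proof}

\section{Non-abelian fundamental groups}\label{sec:pi1}

We return to the general setting of Section \ref{sec:conj}. In Section \ref{sec:general} we construct changes of height which are invisible to the Brauer group. We apply them in Sections \ref{sec:triangle} and \ref{sec:hilb}.

\subsection{Changing the height}\label{sec:general}
For a prime divisor $Z$ of $\ov X$, put $m_Z=m_\alpha$ if $Z\subseteq\ov{D_\alpha}$, and $m_Z=1$ otherwise.

\begin{definition}
An \emph{orbifold cover} is a connected finite \'etale cover of $\ov{X^\circ}$ whose ramification indices over each $Z\not\subseteq\supp E$ divide $m_Z$. These covers are classified by a quotient $\pi_1^{\rm orb}$ of $\pi_1(\ov{X^\circ})$. A set $P\subseteq X^\circ(K)$ is \emph{confined} if, for each orbifold cover, there is one number field over which the cover and all of its points above $P$ are defined.
\end{definition}

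For example, the $S$-integral points of $\mc{X}^\circ$ form a confined set for any finite $S$, by the Chevalley--Weil theorem. For $P\subseteq X^\circ(K)$, we let $\ld_H(P)$ and $\ud_H(P)$ be the lower and upper limits of
\[
\frac{\#\{x\in P:H(x)\leq B\}}{B^a(\log B)^{b-1}}\qquad\text{as }B\to\infty .
\]

\begin{theorem}\label{thm:general}
Suppose that $\pi_1^{\rm orb}$ is non-abelian. Let $\mc{B}\subseteq\Br(X,D,L)$ be a subgroup containing $\Br_1(X,D,L)$ with finite index, and let $H$ be a height on $L$. Let $P\subseteq X^\circ(K)$ satisfy
\begin{equation}\label{hypothesis}
\ud_H(P)<\infty,\qquad\ud_H\big(P\setminus\mc{X}^\circ(\OO_v)\big)\to0\quad\text{as }Nv\to\infty.
\end{equation}
Let $H'$ range over the heights which are $\mc{B}$-equivalent to $H$.
\begin{enumerate}
\item If $P$ is confined and $\ld_H(P)>0$, then $\sup_{H'}\ld_{H'}(P)=\infty$.
\item If $P$ has confined subsets $P_0$ with $\ud_H(P\setminus P_0)$ arbitrarily small, then $\inf_{H'}\ld_{H'}(P)=0$.
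\end{enumerate}
\end{theorem}

The hypothesis in (2) says that finitely many twists of each cover account for nearly all of the points. This is the behaviour found in \cite{Shute} and \cite{BD}. The proof rests on the following lemma.

\begin{lemma}\label{lem:invisible}
Let $\pi_1^{\rm orb}$, $\mc{B}$ and $H$ be as in Theorem \ref{thm:general}, and let $P_0$ be confined. For infinitely many finite places $v$, there is a locally constant function $u_v\colon X(K_v)\to[-2,1]$ which equals $1$ on $P_0\cap\mc{X}^\circ(\OO_v)$ and satisfies
\[
\int_{\Omega_v}u_v(x)e^{2\pi i\inv_v\beta(x)}\dd\tau_v(x)=0\qquad\text{for all }\beta\in\mc{B}.
\]
\end{lemma}

\begin{proof}
As $(X,D)$ is Fano, we have $H^1(X,\OO_X)=0$. So $\Pic\ov X$ is finitely generated, and is unchanged by extension of algebraically closed fields. Choose a dense open $V\subseteq X^\circ$ with $\Pic\ov V=0$. Let $\Lambda=\ov K[V]^\times/\ov K^\times$, a free abelian group of finite rank, and put
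\[
\Lambda'=\{\lambda\in\Lambda\otimes\Q/\Z:m_Z\ord_Z(\lambda)=0\text{ for all }Z\not\subseteq\supp E\}.
\]
Since $E$ is rigid, a function with divisor supported on $E$ is constant. Thus the maps $\ord_Z$ with $Z\not\subseteq\supp E$ are jointly injective on $\Lambda$, and $\Lambda'$ is finite. Write $\Lambda'$ as a direct sum of cyclic groups with generators $f_i\otimes1/n_i$ of order $n_i$. Then $n_i\mid m_Z\ord_Z(f_i)$ for all $Z\not\subseteq\supp E$. By purity of the branch locus, adjoining an $n_i$-th root $g_i$ of $f_i$ gives an orbifold cover.

Choose a Galois orbifold cover $Y$, with non-abelian group $\Gamma$, whose function field contains all the $g_i$. The commutator subgroup $\Gamma'\neq1$ fixes each $g_i$. Let $F/K$ be a finite Galois extension over which the following are defined: $Y$ with its action of $\Gamma$, the $g_i$, a basis of $\Lambda$, the components of $\ov X\setminus\ov V$, and all the points of $Y$ above $P_0$. We take $v$ to be any sufficiently large place which splits completely in $F$, and we embed $F$ in $K_v$.

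Each $x\in\mc{X}^\circ(\OO_v)$ has a Frobenius class in $\Gamma$, which depends only on the reduction of $x$. Let $A_v$ be the set of $x$ for which this class is trivial, and $A_v'$ the set for which it lies in $\Gamma'\setminus\{1\}$. These are compact open subsets of $\Omega_v$, and $A_v$ contains $P_0\cap\mc{X}^\circ(\OO_v)$. The Chebotarev density theorem over finite fields gives
\[
\tau_v(A_v)\to\frac1{\#\Gamma},\qquad\tau_v(A'_v)\to\frac{\#\Gamma'-1}{\#\Gamma}\qquad\text{as }Nv\to\infty.
\]
Hence the function
\[
u_v=1_{A_v}-\frac{\tau_v(A_v)}{\tau_v(A_v')}1_{A_v'}
\]
takes values in $[-2,1]$ and has integral zero. It remains to show that each $\beta\in\mc{B}$ is constant on $(A_v\cup A_v')\cap V(K_v)$, which has full measure in $A_v\cup A'_v$.

Fix finitely many representatives for $\mc{B}/\Br_1(X,D,L)$. They vanish on $\mc{X}^\circ(\OO_v)$ for large $v$, so we may assume that $\beta$ is algebraic. Since $\Pic\ov V=0$ and a basis of $\Lambda$ is defined over $K_v$, the Hochschild--Serre spectral sequence gives
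\[
\Br_1V_{K_v}=\Br K_v\oplus H^2(K_v,\Lambda)=\Br K_v\oplus\Hom_{\rm cts}\big(\Gal(\ov{K_v}/K_v),\Lambda\otimes\Q/\Z\big).
\]
For a character $\xi$ with values in $\Q/\Z$, the homomorphism $f\otimes\xi$ corresponds to the cyclic algebra $(\xi,f)$, whose residue along $Z$ is $\pm\ord_Z(f)\xi$. The components of the complement of $V$ are geometrically irreducible over $K_v$, so a nonzero character stays nonzero over their function fields. The conditions on the residues of $\beta$ therefore say that the associated homomorphism takes values in $\Lambda'$. In other words,
\[
\beta=\beta_0+\sum_i(\xi_i,f_i),\qquad\beta_0\in\Br K_v,\quad n_i\xi_i=0.
\]

Let $x\in(A_v\cup A_v')\cap V(K_v)$, and let $y\in Y(\ov{K_v})$ lie above $x$. The Galois conjugates of $y$ lie in $\Gamma'y$, so $g_i(y)\in K_v$. Thus $f_i(x)$ is an $n_i$-th power for each $i$, and $\beta(x)=\beta_0$, as required.
\end{proof}

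\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $P_0\subseteq P$ be confined, let $n\geq1$ and let $\eps>0$. By \eqref{hypothesis}, we can choose a set $\Sigma$ of $n$ places as in Lemma \ref{lem:invisible}, so large that
\[
P_1=\{x\in P_0:x\in\mc{X}^\circ(\OO_v)\text{ for all }v\in\Sigma\}
\]
satisfies $\ud_H(P_0\setminus P_1)\leq\eps$. For $\mathbf e\in\{\pm1\}^\Sigma$, we define
\[
f_{\mathbf e}=\prod_{v\in\Sigma}\Big(1+\frac{e_vu_v}3\Big),\qquad H_{\mathbf e}=f_{\mathbf e}^{-1/a}H.
\]
Passing from $H$ to $H_{\mathbf e}$ multiplies $\tau_v$ by $1+e_vu_v/3$ for $v\in\Sigma$. By Lemma \ref{lem:invisible}, the two heights are $\mc{B}$-equivalent. On $P_1$, the function $f_{\mathbf e}$ takes the constant value $F_{\mathbf e}=\prod_v(1+e_v/3)$.

To prove (1), we take $P_0=P$, $\eps=\ld_H(P)/2$ and $\mathbf e=(1,\dots,1)$. Then $\ld_{H_{\mathbf e}}(P)\geq(4/3)^n\ld_H(P)/2$, and $n$ is arbitrary.

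To prove (2), we choose the signs at random. We may assume that $\ud_H(P\setminus P_0)\leq\eps$. For $Q\subseteq P$ and $s>a$, put
\[
Z_H(Q,s)=\frac{(s-a)^b}{a(b-1)!}\sum_{x\in Q}H(x)^{-s}.
\]
By partial summation, every limit point of $Z_H(Q,s)$ as $s\to a$ lies between $\ld_H(Q)$ and $\ud_H(Q)$. Divide $P\setminus P_1$ into finitely many sets $Q$ on which all the $u_v$ are constant. Choose a sequence $s\to a$ along which $Z_H(P_1,s)$ and every $Z_H(Q,s)$ converge, and call the latter limits $z(Q)$. Then $\sum_Qz(Q)\leq2\eps$. Taking the limit of $Z_{H_{\mathbf e}}(P,s)$ along the same sequence, we obtain
\begin{equation}\label{random}
\ld_{H_{\mathbf e}}(P)\leq F_{\mathbf e}\,\ud_H(P)+\sum_Qf_{\mathbf e}(Q)z(Q).
\end{equation}

At every point, the average of $f_{\mathbf e}$ over $\mathbf e$ is $1$. By Markov's inequality, the sum in \eqref{random} is at most $6\eps$ for at least two thirds of all $\mathbf e$. The average of $F_{\mathbf e}^{1/2}$ is $\rho^n$, where $\rho=\frac12(\sqrt{4/3}+\sqrt{2/3})<1$. So $F_{\mathbf e}\leq9\rho^{2n}$ for at least two thirds of all $\mathbf e$. Some $\mathbf e$ has both properties, and then
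\[
\ld_{H_{\mathbf e}}(P)\leq9\rho^{2n}\,\ud_H(P)+6\eps.
\]
Since $n$ and $\eps$ are arbitrary, this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:triangle}}\label{sec:triangle}
Here $E=0$ and $b=1$, and all Brauer classes are algebraic by Tsen's theorem. The group $\pi_1^{\rm orb}$ is the spherical triangle group of order $n=2/a$. It is non-abelian, since we have excluded $(2,2,2)$.

We may enlarge $\mc{T}$ so that it is the union of a finite set containing $0,1,\infty$ and finitely many sets $\varphi_j(C_j(\Q))$, where the $C_j$ are smooth projective integral curves and $\deg\varphi_j\geq2$. Wei \cite{Wei} proves that Campana points on a Fano orbifold $(\PP^1,D)$ satisfy weak approximation. By Nakahara and Streeter \cite[Theorem 1.1]{NS}, this implies that they are not thin. So there is a point $x\in\mc{C}_{\mathbf m}\setminus\mc{T}$.

We now use twists of the universal orbifold cover, as in the work of Darmon and Granville \cite{DG} and Beukers \cite{Beukers}. This cover has genus zero, and Klein's formulas give a model of it over $\Q$. Over $X^\circ$ this model is a torsor under a finite \'etale group scheme. Twisting by the fibre above $x$, we obtain a model with a rational point $y$ above $x$. It is thus a map $\varphi\colon\PP^1\to\PP^1$ of degree $n$, defined over $\Q$.

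The map $\varphi$ does not factor through any $\varphi_j$ over $\Q$, because $\varphi(y)\notin\mc{T}$. So the pullback of $\varphi_j$ along $\varphi$ has no component of degree one, and $\varphi^{-1}(\mc{T})\cap\PP^1(\Q)$ is thin. We can write
\[
\varphi=[c_0F_0^{m_0}:c_\infty F_\infty^{m_\infty}],\qquad c_0F_0^{m_0}-c_\infty F_\infty^{m_\infty}=c_1F_1^{m_1},
\]
with nonzero integers $c_i$ and integral binary forms $F_i$, no two of which have a common zero. Hence for $p$ outside a finite set $S_0$, every $\Q_p$-point above $X^\circ$ maps into $\Omega_p$. For $p\in S_0$, some neighbourhood $W_p$ of $y$ maps into the open set $\Omega_p$. Therefore
\[
P=\{\varphi(z):z\in\PP^1(\Q),\ z\in W_p\text{ for all }p\in S_0\}\setminus\mc{T}
\]
is a subset of $\mc{C}_{\mathbf m}\setminus\mc{T}$.

Every point above $P$ is defined over the field of definition of the deck transformations of $\varphi$, so $P$ is confined. Write $\operatorname{ht}$ for the usual height on $\PP^1$, so that $H(\varphi(z))\asymp\operatorname{ht}(z)^n$. There are $\asymp R^2$ points $z$ with $\operatorname{ht}(z)\leq R$ which lie in all the $W_p$, and $o(R^2)$ of them lie in a given thin set \cite[Section 3.4]{Serre}. Hence $0<\ld_H(P)\leq\ud_H(P)<\infty$. Finally, if $p$ is large and $\varphi(z)\notin\mc{X}^\circ(\Z_p)$, then $z$ reduces to one of the $O(1)$ zeros of $F_0F_1F_\infty$ in $\PP^1(\F_p)$. So $\ud_H(P\setminus\mc{X}^\circ(\Z_p))\ll1/p$. The result now follows from part (1) of Theorem \ref{thm:general}.\qed

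\subsection{Proof of Theorem \ref{thm:hilb}}\label{sec:hilb}
We begin with the geometry. It is classical that $X=\Hilb^3(\PP^3)$ is smooth and irreducible of dimension $9$. A general subscheme is given in affine coordinates by $f(t_1)=0$, $t_2=g_2(t_1)$, $t_3=g_3(t_1)$, for a unique monic cubic $f$ and unique quadratics $g_2,g_3$. So $X$ is rational, and $X(\Q)$ is not thin.

Let $N$ be the prime divisor of non-reduced subschemes. Away from codimension $2$, the variety $X$ is the quotient by $S_3$ of the blow-up of $(\PP^3)^3$ along the three diagonals. The diagonals have codimension $3$, and the quotient map is simply ramified over $N$. Hence
\[
-K_X=4L-\tfrac12N
\]
in $\Pic X\otimes\Q$. This is also the determinant of the rank $3$ bundle whose fibre at a subscheme $x$ is $H^0(x,\OO(4))$. It is therefore the Pl\"ucker class for the embedding of $X$ in a Grassmannian by means of quartics, and so $X$ is Fano.

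The Hilbert--Chow morphism is birational and contracts $N$. So $a=4$, the divisor $E=\frac12N$ is rigid, and $X^\circ=U=X\setminus N$. The variety $\ov U$ has an \'etale $S_3$-cover by the complement of the diagonals in $(\PP^3)^3$. It follows that $\pi_1^{\rm orb}$ is non-abelian, and that $\Pic\ov U$ has rank one, so $b=1$. The cover has trivial Brauer group by purity. Hence $\Br\ov U$ is killed by $6$, and is finite. We may thus take $\mc{B}=\Br U$ in Theorem \ref{thm:general}. For $\mc{X}^\circ$ we take the locus of \'etale subschemes in the Hilbert scheme over $\Z$.

Every $x\in\mc{P}$ comes from a point $z\in\PP^3(F)$, where $F$ is a cubic field. By Gauss's lemma, $H(x)\asymp H_F(z)$, where
\[
H_F(z)=(N\mathfrak a)^{-1}\prod_{\sigma\colon F\to\C}\max_i|\sigma z_i|
\]
and $\mathfrak a$ is the fractional ideal generated by the coordinates of $z$. The conjugates of $z$ span a plane precisely when its coordinates generate a subgroup of finite index in $\mathfrak a$. We denote this index by $n(z)$. Let $\Delta_F$, $h_F$ and $R_F$ be the discriminant, class number and regulator of $F$, and put $w_F=h_FR_F/\Delta_F^2$.

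\begin{lemma}\label{lem:cubic}
Let $\ell$ be $1$ or a prime. The number of $z\in\PP^3(F)$ with $H_F(z)\leq B$, $n(z)<\infty$ and $\ell\mid n(z)$ is $O(w_F\ell^{-2}B^4)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
We scale $z$ so that $\mathfrak a$ is one of $h_F$ fixed ideals. After we subtract its mean, the vector $(\log\max_i|\sigma z_i|)_\sigma$ lies in the real span of the logarithmic unit lattice. Nonzero vectors of this lattice have length $\gg1$, so the quotient torus is covered by $O(R_F)$ unit balls. Scaling $z$ by a unit, we may assume that our vector is within distance $1$ of one of $O(R_F)$ fixed vectors $(t_\sigma)$ with sum zero. All four coordinates then lie in a symmetric convex body
\[
\{\xi\in F\otimes\R:|\sigma\xi|\leq e^{t_\sigma+1}(B\,N\mathfrak a)^{1/3}\text{ for all }\sigma\},
\]
of volume $O(B\,N\mathfrak a)$. They also lie in one of the $O(\ell^2)$ sublattices of index $\ell$ in $\mathfrak a$, and these have covolume $\asymp\ell\,|\Delta_F|^{1/2}N\mathfrak a$.

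If any $z$ occurs for a given body and sublattice, then the body contains three independent vectors of the sublattice. It then contains $O(B/(\ell|\Delta_F|^{1/2}))$ lattice vectors in all. Taking the fourth power and multiplying by $h_FR_F\ell^2$ proves the lemma.
\end{proof}

We have $h_FR_F\ll|\Delta_F|^{1/2}(\log|\Delta_F|)^2$, and there are $O(T)$ cubic fields with $|\Delta_F|\leq T$ by \cite{DH}. Hence $\sum_Fw_F$ converges, and Lemma \ref{lem:cubic} with $\ell=1$ gives $\ud_H(\mc{P})<\infty$.

For the lower bound, fix $F$. By Schanuel's theorem \cite{Schanuel}, there are $\gg B^4$ points $z\in\PP^3(F)$ with $H_F(z)\leq B$. The condition $n(z)<\infty$ defines a dense open subset of the Weil restriction of $\PP^3_F$ to $\Q$. Finitely many of its translates under $\mathrm{GL}_4(F)$ cover the whole variety, and each translation changes $H_F$ by a bounded factor. Therefore $\ld_H(\mc{P})>0$.

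If $p\nmid\Delta_Fn(z)$, then $\operatorname{Spec}(\OO_F\otimes\Z_p)$ is \'etale over $\Z_p$, and $z$ embeds it as a closed subscheme of $\PP^3_{\Z_p}$. Thus $x\in\mc{X}^\circ(\Z_p)$. Let $P_T$ be the set of $x\in\mc{P}$ which lie in $\mc{X}^\circ(\Z_p)$ for all $p>T$. This set is confined, and Lemma \ref{lem:cubic} gives
\[
\ud_H(\mc{P}\setminus P_T)\ll\sum_{|\Delta_F|>T}w_F+\sum_{p>T}p^{-2}\sum_Fw_F,
\]
which tends to zero as $T\to\infty$. This verifies both \eqref{hypothesis} and the hypothesis in part (2) of Theorem \ref{thm:general}, and Theorem \ref{thm:hilb} follows.\qed

\begin{remark}\label{rem:proposal}
Our results suggest that the two corrections should be made in a definite order. One should first pass to the $K$-forms $Y$ of the universal orbifold cover, discarding those with a larger exponent $b$. For each $Y$, one should form a constant $c(Y)$ as in \eqref{cltt}, using the full Brauer group of the orbifold $Y$ and integrating over the preimages of the sets $\Omega_v$. The leading constant should then be
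\[
\sum_Y\frac{c(Y)}{\#\operatorname{Aut}(Y/X)}.
\]
For complete conics, the proof of Lemma \ref{lem:brauer} shows that $\pi_1(\ov{X^\circ})=\Z/3\Z$. Since $\pi_1^{\rm orb}$ is generated by elements of order dividing $2$, it is trivial, and we recover the constant in Theorem \ref{thm:conics}. In the examples of \cite{BVV} and \cite{Shute}, the forms $Y$ are the conics over which those authors sum. For $\Hilb^3(\PP^3)$ they correspond to cubic fields, as in \cite{Widmer}. We do not prove this formula in general, and even the convergence of the sum requires bounds for the number of fields with a given Galois group.
\end{remark}

\end{document}
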